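\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[breaklinks]{hyperref}

\theoremstyle{definition}
\newtheorem*{question}{Question}
\newtheorem{nthm}{Theorem}[section]
\newtheorem{nlemma}[nthm]{Lemma}
\newtheorem{nprop}[nthm]{Proposition}
\newtheorem{ncor}[nthm]{Corollary}
\newtheorem{defi}[nthm]{Definition}
\newtheorem{eg}[nthm]{Example}
\newtheorem{remark}[nthm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\title{Birkhoff standard forms, cyclic lattices and irreducible constituents}
\author{Claude}
\date{Autonomous unpublished manuscript}
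\maketitle

\begin{abstract}
This paper studies how far the Poincar\'e rank of a linear differential system has to be raised in order to bring it to Birkhoff standard form by a meromorphic gauge transformation. We prove that a system of size $n \geq 4$ and Poincar\'e rank $r$, whose irreducible constituents have size at most $d$, has a standard form of rank less than $r(1+d/n)+3$. For $2 \leq d \leq n/2$ we construct systems which need rank greater than $r(1+d/n)-2r/n-1$. In this range the optimal rank is thus $r(1+d/n)$, up to an error less than $3$ once $n \geq r$. The main tool is a theorem which trivialises a vector bundle on $\PP^1$ by modifying it along a cyclic vector.
\end{abstract}

\tableofcontents

\section{Introduction}
Birkhoff asserted \cite{Bir} that a system of $n$ linear differential equations
\begin{equation}
\label{system}
x\frac{dY}{dx} = A(x)Y, \qquad A(x) = \sum_{j \leq r} A_j x^j,
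\end{equation}
convergent near $x = \infty$, can be transformed into one whose matrix is a polynomial of degree at most $r$. For gauge transformations which are holomorphic and invertible at $\infty$ this is false, as shown by Gantmacher \cite{Gan} and Masani \cite{Mas}. Turrittin \cite{Tur} showed that a polynomial matrix can always be reached by a meromorphic transformation, provided that its degree is allowed to exceed $r$. Birkhoff's reduction problem concerns the degree which is needed; see \cite{Bal04} for a survey, and \cite{Sab} for the role of such normal forms in the construction of Frobenius manifolds.

Degree $r$ is known to suffice in several settings. Turrittin \cite{Tur} treats the case where $A_r$ has distinct eigenvalues. Jurkat-Lutz-Peyerimhoff \cite{JLP} treat $n=2$, and Balser \cite{Bal89} treats $n=3$. Bolibruch \cite{Bol} proves that degree $r$ suffices for every irreducible system, and Balser-Bolibruch \cite{BB} give sufficient conditions for reducible ones. For arbitrary systems, Gontsov-Vyugin \cite{GV} estimate the degree in the setting of the generalised Riemann-Hilbert problem. We will bound it in terms of the relative size of the largest irreducible constituent, and show that the bound is essentially optimal whenever this relative size is at most one half.

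\subsection{Standard forms and constituents}
Let $K$ be the field of germs of meromorphic functions at $x=\infty$. Two systems are \emph{equivalent} if they differ by a gauge transformation in $GL_n(K)$. The system \eqref{system} is said to have Poincar\'e rank at most $r$. We always take $r \geq 1$.

\begin{defi}\text{ }
\begin{enumerate}
\item A \emph{standard form of rank $R$} is a system whose matrix is a polynomial in $x$ of degree at most $R$.
\item The \emph{constituents} of a system are the composition factors of the associated differential module over $K$. These are the diagonal blocks in a finest block triangular form.
\item $R(n,d,r)$ is the least integer $R$ with the following property: every system of size $n$ and Poincar\'e rank at most $r$, whose constituents have size at most $d$, is equivalent to a standard form of rank $R$.
\end{enumerate}
\end{defi}

\subsection{The optimal Poincar\'e rank}
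Our main result is an upper bound. It makes no assumption on the leading coefficient, the formal type or the monodromy.

\begin{nthm}[see Section \ref{concluding}]
\label{upper bound}
For all $n,d,r \geq 1$ we have
\begin{equation}
R(n,d,r) \leq r + \left\lceil \frac{rd+4}{n} \right\rceil + 1.
\end{equation}
\end{nthm}

The term $rd/n$ is really present:

\begin{nthm}[see Section \ref{example section}]
\label{lower bound}
For $2 \leq d \leq n/2$ and $r \geq 1$ we have
\begin{equation}
R(n,d,r) > r + \frac{r(d-2)}{n-1} - \frac{2}{d}.
\end{equation}
\end{nthm}

Together the two theorems give:

\begin{ncor}
\label{optimal rank}
Let $2 \leq d \leq n/2$. Then
\begin{equation}
-1-\frac{2r}{n} \;<\; R(n,d,r) - r\left(1+\frac{d}{n}\right) \;<\; 3.
\end{equation}
In particular, $R(n,d,r)$ differs from $r(1+d/n)$ by less than $3$ when $n \geq r$.
\end{ncor}

\begin{eg}
Let $n \geq 4$. If no constituent occupies more than half of the system, there is a standard form of rank less than $3r/2+3$, and the factor $3/2$ cannot be lowered. If the constituents have size at most $n/r$, there is one of rank $r+3$. On the other hand, $R(12,6,r) > r$ for every $r$, so the rank cannot always be preserved.
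\end{eg}

\subsection{Cyclic lattices}
Set $z = 1/x$ and $\theta = x\,d/dx$. As usual (see \cite[Chapter~IV]{Sab}), a lattice $\Lambda$ at $\infty$ determines a vector bundle $E(\Lambda)$ on $\PP^1$, and we obtain a standard form of rank $R$ if $\Lambda$ is preserved by $z^R\theta$ and $E(\Lambda)$ is trivial. We measure the failure of triviality as follows.

\begin{defi}
\label{bounded}
A vector $a \in \RR^n$ is \emph{$h$-bounded} if for every $k$ and every subset $I \subset \{1,\dots,n\}$ of size $k$:
\begin{equation}
\sum_{i \in I} a_i - \frac{k}{n}\sum_{i=1}^n a_i \leq h\,\frac{k(n-k)}{2}.
\end{equation}
\end{defi}

Theorem \ref{upper bound} rests on the following result.

\begin{nthm}[see Theorem \ref{trivialisation}]
\label{trivialisation in intro}
Suppose that $z^r\theta$ preserves $\Lambda$ and acts on $\Lambda/z\Lambda$ with a cyclic vector. Suppose that the splitting type of $E(\Lambda)$ is $h$-bounded, for an integer $h \geq 1$. Then there exists a lattice $\Lambda'$, preserved by $z^{r+h+1}\theta$, such that $E(\Lambda')$ is trivial.
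\end{nthm}

The hypothesis allows the splitting type to spread over an interval of length about $hn$. A constituent of size $d$ only creates a spread of about $rd$, which is how the ratio $d/n$ arises. To apply the theorem we construct a lattice which has a cyclic vector, and for which all the constituents give bundles of nearly the same slope.

\begin{remark}
Two of our ingredients are due to Bolibruch. The first is the bound on the splitting type of an irreducible connection (Lemma \ref{gaps}), see \cite{Bol} and \cite{AB}. The second is the use of a single Jordan block to order the exponents of a logarithmic lattice (Lemma \ref{lattices at zero}), which drives his counterexamples to Hilbert's 21st problem \cite{AB}. Lattices with a cyclic leading term are closely related to opers; compare Frenkel-Zhu \cite{FZ}.
\end{remark}

\subsection{The remaining case}
We do not determine the optimal rank for systems with a constituent of size $d > n/2$. Theorem \ref{upper bound} still applies to them, but it need not be sharp, and for an irreducible system it is weaker than Bolibruch's theorem. Our construction never changes the lattice at $x = 0$, and one should be able to gain something by doing so.

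\begin{question}
Is there a constant $C$ such that $R(n,n,r) \leq 3r/2 + C$ for all $n$ and $r$?
\end{question}

By Theorem \ref{upper bound} and Bolibruch's theorem, only reducible systems with a constituent of size greater than $n/2$ remain to be considered.

\subsection{Outline of the paper}
Section \ref{lattices section} recalls the dictionary between lattices and vector bundles. In Section \ref{cyclic section} we construct a cyclic lattice adapted to a composition series, and bound its splitting type. Section \ref{trivialising section} proves Theorem \ref{trivialisation in intro} by degenerating to a nilpotent model, and deduces Theorem \ref{upper bound}. In Section \ref{example section} we study an explicit family of systems and prove Theorem \ref{lower bound}. Appendix \ref{sorting appendix} contains a combinatorial lemma used in Section \ref{trivialising section}.

\section{Lattices and vector bundles}
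\label{lattices section}
Write $\hK = \CC((z))$ and $O = \CC[[z]]$. Note that $\theta z = -z$, and that $\theta(f)$ has zero constant term for every $f \in \hK$. A \emph{connection} is a finite-dimensional $K$-vector space $V$ with an additive map $\theta: V \rightarrow V$ such that $\theta(fv) = \theta(f)v + f\theta(v)$. A \emph{formal connection} is the same thing over $\hK$, and we write $\widehat{V} = \hK \otimes_K V$. The system \eqref{system} corresponds to $K^n$ with the operator $x\,d/dx - A$. A standard form of rank $R$ is thus a basis of $V$ in which the matrix of $\theta$ is a polynomial in $x$ of degree at most $R$.

\begin{defi}
A \emph{lattice} in a formal connection is the $O$-span $\Lambda$ of a basis. It has \emph{level $r$} if $z^r\theta(\Lambda) \subset \Lambda$. Its \emph{exponent} $\ex(\Lambda) \in \CC$ is the constant term of the trace of the matrix of $\theta$ in a basis of $\Lambda$.
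\end{defi}

A change of basis with determinant $\Delta$ adds $\theta(\Delta)/\Delta$ to the trace. So the exponent is well-defined, and $\ex(z\Lambda) = \ex(\Lambda) - n$ in dimension $n$. A lattice of level $r$ induces lattices of level $r$ on subconnections and quotients, and the exponent is additive in the resulting exact sequences. A system of Poincar\'e rank at most $r$ comes with a lattice of level $r$.

\subsection{Splitting types}
We use the following form of the Birkhoff-Grothendieck theorem, see \cite[Chapter~I]{Sab}.

\begin{nthm}
\label{BG}
Let $\Lambda$ be the $O$-span of a basis of $\hK^n$, and $\Gamma$ the $\CC[x]$-span of another basis. Then there are unique integers $a_1 \geq \dots \geq a_n$ for which $\Lambda$ has a basis $f_1,\dots,f_n$ such that $z^{a_1}f_1,\dots,z^{a_n}f_n$ is a basis of $\Gamma$.
\end{nthm}

Call $a = (a_1,\dots,a_n)$ the \emph{type} of $(\Gamma,\Lambda)$, and $f_1,\dots,f_n$ a \emph{splitting basis}.

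Now let $V$ be a connection. Its horizontal sections form a local system on a punctured disk around $\infty$, which extends uniquely to $\CC^*$. Extend the associated flat bundle over $x=0$ by Deligne's extension \cite[Proposition~II.5.4]{Del}. Thus $\theta$ preserves the extension, and the eigenvalues of the induced endomorphism $\Res$ of the fibre at $0$ have real parts in $[0,1)$. Every lattice $\Lambda \subset \widehat{V}$ has a basis contained in $V$, and so extends the bundle over $\infty$. We denote the resulting bundle on $\PP^1$ by $E(\Lambda)$. As Deligne's extension is an exact functor, a filtration of $V$ by subconnections gives a filtration of $E(\Lambda)$ by subbundles, whose quotients are the bundles of the induced lattices.

Let $\Gamma \subset V$ be the space of sections of $E(\Lambda)$ which are holomorphic on $\CC$ and meromorphic at $\infty$. It does not depend on $\Lambda$, it is the $\CC[x]$-span of a basis of $V$, and $\theta(\Gamma) \subset \Gamma$. If $(\Gamma,\Lambda)$ has type $a$, then $E(\Lambda) \cong \bigoplus_i \OO(a_i)$. We also call $a$ the type of $\Lambda$. Comparing the traces of $\theta$ in the bases $f_i$ and $z^{a_i}f_i$ gives the Fuchs relation:
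\begin{equation}
\label{Fuchs}
\deg E(\Lambda) = \sum_i a_i = \ex(\Lambda) - \tr \Res.
\end{equation}

\begin{nlemma}
\label{type zero}
If $\widehat{V}$ has a lattice of level $R$ and type $0$, then $V$ has a standard form of rank $R$.
\end{nlemma}
\begin{proof}
A splitting basis is a basis of both $\Gamma$ and $\Lambda$. The matrix of $\theta$ in this basis has entries in $\CC[x] \cap z^{-R}O$.
\end{proof}

\subsection{Irreducible connections}
\begin{nlemma}[Bolibruch]
\label{gaps}
Let $V$ be irreducible, and let $\Lambda \subset \widehat{V}$ be a lattice of level $r$ and type $a$. Then $a_k - a_{k+1} \leq r$ for all $k$. In particular $a$ is $r$-bounded.
\end{nlemma}
\begin{proof}
Let $f_i$ be a splitting basis, set $g_i = z^{a_i}f_i$ and write $\theta g_i = \sum_j B_{ji}g_j$ with $B_{ji} \in \CC[x]$. As $\Lambda$ has level $r$, we have $\deg B_{ji} \leq r + a_j - a_i$ for $j \neq i$. If $a_k - a_{k+1} > r$, then $B_{ji} = 0$ for $i \leq k < j$, so that $g_1,\dots,g_k$ span a proper subconnection. This proves the first claim. For the second, we compute:
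\begin{equation}
\sum_{i \leq k} a_i - \frac{k}{n}\sum_i a_i = \frac{1}{n}\sum_{i \leq k < j}(a_i - a_j) \leq \frac{r}{n}\sum_{i \leq k < j}(j-i) = r\,\frac{k(n-k)}{2}. \qedhere
\end{equation}
\end{proof}

\section{Cyclic lattices adapted to a composition series}
\label{cyclic section}
Throughout this section we fix $r \geq 1$ and set $\delta = z^r\theta$. All formal connections are assumed to admit a lattice of level $r$; this passes to subquotients.

\begin{defi}
Let $\Lambda$ be a lattice of level $r$. Its \emph{leading term} is the endomorphism of $\Lambda/z\Lambda$ induced by $\delta$. We say $\Lambda$ is \emph{cyclic} if its leading term has a cyclic vector.
\end{defi}

\subsection{Irreducible formal connections}
\begin{nlemma}
\label{cyclic irreducible}
An irreducible formal connection $F$ has a cyclic lattice $\Lambda_F$ with $0 \leq \operatorname{Re}\ex(\Lambda_F) < \dim F$.
\end{nlemma}
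\begin{proof}
Take a non-zero vector $v$ in a lattice of level $r$. The module $\sum_{i \geq 0} O\,\delta^i v$ is contained in that lattice, so it is finitely generated. It is preserved by $\delta$, so it spans $F$ by irreducibility. It is therefore a lattice of level $r$, and the class of $v$ is a cyclic vector for its leading term. As $r \geq 1$, multiplication by a power of $z$ does not change the leading term. We use this to normalise the exponent.
\end{proof}

Fix one such pair $(F,\Lambda_F)$ for each isomorphism class of irreducible formal connections.

\begin{defi}
Let $W$ be a formal connection with a composition series. A lattice of level $r$ in $W$ is \emph{adapted} if each composition factor, with its induced lattice, is isomorphic to one of the chosen pairs $(F,\Lambda_F)$.
\end{defi}

\subsection{Extensions}
We need the formal index theorem.

\begin{nthm}[{Malgrange \cite{Mal}}]
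\label{index}
On any formal connection, the kernel and cokernel of $\theta$ have the same finite dimension over $\CC$.
\end{nthm}

For formal connections $F$ and $W$, the space $\Hom_{\hK}(F,W)$ is a formal connection, on which $\delta$ acts by $\delta(X) = \delta \circ X - X \circ \delta$.

\begin{nlemma}
\label{surjectivity}
Let $\Lambda \subset W$ be adapted, and let $(F,\Lambda_F)$ be one of the chosen pairs. Then
\begin{equation}
\Hom_{\hK}(F,W) = z\Hom_O(\Lambda_F,\Lambda) + \delta\big(\Hom_{\hK}(F,W)\big).
\end{equation}
\end{nlemma}
\begin{proof}
First let $W$ be irreducible. The kernel of $\theta$ on $\Hom_{\hK}(F,W)$ consists of the morphisms of connections. If $W \not\cong F$ it vanishes, so $\theta$ and $\delta$ are surjective by Theorem \ref{index}. Otherwise we may take $(W,\Lambda) = (F,\Lambda_F)$. The kernel is then a finite-dimensional division algebra over $\CC$, so the cokernel of $\theta$ is one-dimensional. It is spanned by the identity, because $\tr\theta(X) = \theta(\tr X)$ has zero constant term. The cokernel of $\delta$ is therefore spanned by $z^r \cdot \mathrm{id}$, which lies in $z\Hom_O(\Lambda_F,\Lambda_F)$.

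In general, let $W'$ be the last proper term of the composition series, and let $B \in \Hom_{\hK}(F,W)$. Write the image of $B$ in $\Hom_{\hK}(F,W/W')$ in the required form, and lift both terms. After subtracting the lifts, $B$ takes values in $W'$, and we conclude by induction on the length.
\end{proof}

\begin{nprop}
\label{adapted cyclic}
For every composition series of a formal connection $W$ there exists a lattice which is both adapted and cyclic.
\end{nprop}
\begin{proof}
We use induction on the length, starting from Lemma \ref{cyclic irreducible}. Let $W'$ be the last proper term of the series, with an adapted cyclic lattice $\Lambda'$. Identify $W/W'$ with a chosen $F$, of dimension $e$. Let $\Phi'$ and $\Phi_F$ be the leading terms of $\Lambda'$ and $\Lambda_F$, with cyclic vectors $w$ and $u$. Choose $B_0 \in \Hom_O(\Lambda_F,\Lambda')$ whose reduction $\overline{B}_0$ modulo $z$ satisfies
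\begin{equation}
\overline{B}_0(\Phi_F^i u) = 0 \text{ for } 0 \leq i < e-1, \qquad \overline{B}_0(\Phi_F^{e-1}u) = w.
\end{equation}
A $\hK$-linear splitting $\iota: F \rightarrow W$ gives an element $B = \delta \circ \iota - \iota \circ \delta \in \Hom_{\hK}(F,W')$. Replacing $\iota$ by $\iota + X$ replaces $B$ by $B + \delta(X)$. By Lemma \ref{surjectivity}, applied to $B - B_0$, we can thus arrange that
\begin{equation}
B \in B_0 + z\Hom_O(\Lambda_F,\Lambda').
\end{equation}
Then $\Lambda = \Lambda' \oplus \iota(\Lambda_F)$ has level $r$ and is adapted. Its leading term is
\begin{equation}
\Phi = \begin{pmatrix} \Phi' & \overline{B}_0 \\ 0 & \Phi_F \end{pmatrix}.
\end{equation}
The vectors $\Phi^i(0,u)$ with $i < e$ span $0 \oplus \Lambda_F/z\Lambda_F$, and $\Phi^e(0,u)$ equals $(w,0)$ modulo this subspace. As $w$ is cyclic for $\Phi'$, the vector $(0,u)$ is cyclic for $\Phi$.
\end{proof}

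\subsection{The type of an adapted lattice}
\begin{nprop}
\label{initial lattice}
Let $V$ be a connection of dimension $n$ which admits a lattice of level $r$, and whose composition factors have dimension at most $d$. Then $\widehat{V}$ has a cyclic lattice of level $r$ whose type is $(rd+4)/n$-bounded.
\end{nprop}
\begin{proof}
Choose a composition series of $V$, with factors of dimensions $m_j \leq d$, and refine its completion to a composition series of $\widehat{V}$. Let $\Lambda$ be an adapted cyclic lattice, of type $a$. Then $E(\Lambda)$ has a filtration with quotients $E_j$ of rank $m_j$. The type of each $E_j$ is $r$-bounded by Lemma \ref{gaps}. In the Fuchs relation \eqref{Fuchs} for $E_j$, both terms on the right have real part in $[0,m_j)$. The slope $\mu_j = \deg E_j/m_j$ therefore lies in $(-1,1)$.

The subbundle $\OO(a_1) \oplus \dots \oplus \OO(a_k)$ induces subsheaves of the $E_j$, of ranks $k_j$ with $\sum_j k_j = k$. A subsheaf of rank $k_j$ has degree at most the sum of the $k_j$ largest entries of the type of $E_j$. So
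\begin{equation}
\label{subbundle estimate}
a_1 + \dots + a_k \leq \sum_j k_j\mu_j + \frac{r}{2}\sum_j k_j(m_j - k_j).
\end{equation}
For the first sum, we use $\sum_i a_i = \sum_j m_j\mu_j$ to find:
\begin{equation}
\sum_j k_j\mu_j - \frac{k}{n}\sum_i a_i = \frac{1}{n}\sum_{j,l} k_j(m_l - k_l)(\mu_j - \mu_l) \leq \frac{2k(n-k)}{n}.
\end{equation}
For the second, the Cauchy-Schwarz inequality gives:
\begin{equation}
\sum_j k_j(m_j - k_j) \leq d\sum_j \left(k_j - \frac{k_j^2}{m_j}\right) \leq d\left(k - \frac{k^2}{n}\right) = \frac{d\,k(n-k)}{n}.
\end{equation}
Substituting both into \eqref{subbundle estimate} proves the result.
\end{proof}

\section{Trivialising along a cyclic vector}
\label{trivialising section}
In this section we prove Theorem \ref{trivialisation in intro}. The proof passes through limits in which the differential operator becomes $\hK$-linear, so we work in a setting which includes both cases.

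\subsection{Triples}
\begin{defi}
Let $W$ be a $\hK$-vector space of dimension $n$. A \emph{triple} $(\Gamma,\Lambda,\delta)$ consists of:
\begin{itemize}
\item The $\CC[x]$-span $\Gamma$ of a basis of $W$, and the $O$-span $\Lambda$ of a basis of $W$.
\item An additive map $\delta: W \rightarrow W$ with $\delta(fw) = f\delta(w) + cz^r\theta(f)w$, for some $c \in \CC$ and $r \geq 1$. We allow $c=0$.
\end{itemize}
We require that $\delta(\Lambda) \subset \Lambda$, and that there exists a \emph{generator}: a vector $v \in \Lambda$ such that $v,\delta v,\dots,\delta^{n-1}v$ is a basis of $\Lambda$. The \emph{type} of the triple is that of $(\Gamma,\Lambda)$.
\end{defi}

The generators are the lifts of the cyclic vectors of $\delta$ on $\Lambda/z\Lambda$. For a generator $v$ and $b \in \ZZ^n$, set
\begin{equation}
\Lambda(v,b) = \bigoplus_{j=1}^n O\,z^{b_j}\delta^{n-j}v.
\end{equation}

\begin{nlemma}
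\label{new level}
If $0 \leq b_j - b_{j+1} \leq H$ for all $j$, where $H \geq 0$ is an integer, then $z^H\delta$ preserves $\Lambda(v,b)$.
\end{nlemma}
\begin{proof}
Modulo $\Lambda(v,b)$, the operator $z^H\delta$ sends the $j$th basis vector to $z^{H+b_j}\delta^{n-j+1}v$. For $j \geq 2$ this lies in $\Lambda(v,b)$ as $H + b_j \geq b_{j-1}$. For $j = 1$ it lies in $z^{b_1}\Lambda \subset \Lambda(v,b)$.
\end{proof}

\begin{defi}
A vector $b \in \ZZ^n$ \emph{trivialises} a triple if there exists a generator $v$ such that $(\Gamma,\Lambda(v,b))$ has type $0$.
\end{defi}

\begin{eg}
\label{model}
For integers $a_1 \geq \dots \geq a_n$, the \emph{nilpotent model} $\MM(a)$ is the following triple of type $a$. The lattice $\Lambda$ has basis $f_1,\dots,f_n$, the module $\Gamma$ has basis $z^{a_i}f_i$, and $\delta$ is the $\hK$-linear map $N$ given by
\begin{equation}
Nf_1 = 0, \qquad Nf_i = f_{i-1} \text{ for } i \geq 2.
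\end{equation}
A vector in $\Lambda$ is a generator if and only if its coefficient of $f_n$ is a unit. Taking $v = f_n$ shows that $a$ trivialises $\MM(a)$.
\end{eg}

\subsection{Degeneration to the nilpotent model}
We will show that $\MM(a)$ is the worst triple of type $a$. First we choose a good splitting basis.

\begin{nlemma}
\label{Hessenberg}
Every triple has a splitting basis $f_1,\dots,f_n$ such that for $i \geq 2$:
\begin{equation}
\label{Hessenberg equation}
\delta f_i \in f_{i-1} + \CC f_i + \dots + \CC f_n + z\Lambda.
\end{equation}
\end{nlemma}
\begin{proof}
Start with any splitting basis. Let $\Phi$ be the endomorphism of $\Lambda/z\Lambda$ induced by $\delta$, and $u$ a cyclic vector. Let $F_k \subset \Lambda/z\Lambda$ be spanned by the classes of $f_1,\dots,f_k$. Write $y_1(s),\dots,y_n(s)$ for the coordinates of $e^{s\Phi}u$. As $u$ is cyclic, these entire functions are linearly independent. So for each $k<n$ the Wronskian of $y_{k+1},\dots,y_n$ is not identically zero. Choose $s$ at which none of these Wronskians vanishes, and set
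\begin{equation}
u' = e^{s\Phi}u, \qquad W_m = \langle u',\Phi u',\dots,\Phi^{m-1}u'\rangle.
\end{equation}
The non-vanishing of the Wronskians says that $\Lambda/z\Lambda = F_k \oplus W_{n-k}$ for all $k$.

Let $f'_i$ be the unique $\CC$-linear combination of $f_1,\dots,f_i$ whose class is congruent to $\Phi^{n-i}u'$ modulo $W_{n-i}$. The classes of $f'_i,\dots,f'_n$ then span $W_{n-i+1}$. So the $f'_i$ form a basis of $\Lambda$, and they satisfy \eqref{Hessenberg equation}. The change of basis is constant and triangular, and $z^{a_i}f_j = x^{a_j-a_i} \cdot z^{a_j}f_j$ with $a_j \geq a_i$ for $j \leq i$. Hence the $z^{a_i}f'_i$ form a basis of $\Gamma$.
\end{proof}

\begin{nprop}
\label{degeneration}
If $b$ trivialises $\MM(a)$, then $b$ trivialises every triple of type $a$.
\end{nprop}
\begin{proof}
Let $(\Gamma,\Lambda,\delta)$ be a triple of type $a$. Use the basis of Lemma \ref{Hessenberg} to identify $\Gamma$ and $\Lambda = O^n$ with those of $\MM(a)$. In these coordinates $\delta = cz^r\theta + \sum_{k \geq 0} \Phi_k z^k$, for constant matrices $\Phi_k$. For $\tau \in \CC^*$ define
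\begin{equation}
S_\tau\Big(\sum_i y_i(z)f_i\Big) = \sum_i \tau^i y_i(\tau^n z)f_i, \qquad \delta_\tau = \tau\, S_\tau \circ \delta \circ S_\tau^{-1}.
\end{equation}
The map $S_\tau$ preserves $\Gamma$ and $\Lambda$, and sends each lattice to a lattice of the same type. In $\delta_\tau$, the term $cz^r\theta$ is multiplied by $\tau^{1+nr}$, and the $(j,i)$ entry of $\Phi_k$ by $\tau^{1+nk+j-i}$. The latter exponent is positive unless $k = 0$ and $j \leq i-1$. By \eqref{Hessenberg equation}, the $(j,i)$ entry of $\Phi_0$ is $1$ for $j = i-1$ and $0$ for $j < i-1$. So modulo any power of $z$, the action of $\delta_\tau$ on $\Lambda$ is polynomial in $\tau$, with $\delta_0 = N$.

Let $w$ be a generator by which $b$ trivialises $\MM(a)$. Let $P_\tau$ be the matrix with columns $\delta_\tau^{n-1}w,\dots,\delta_\tau w,w$. We have $P_0 \in GL_n(O)$, so $P_\tau \in GL_n(O)$ for small $\tau$. For such $\tau$, set
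\begin{equation}
\Lambda_b = \bigoplus_j O z^{b_j}f_j, \qquad \Lambda^\tau = P_\tau\Lambda_b.
\end{equation}
The entries of the type of $(\Gamma,\Lambda^\tau)$ add up to $\sum_i a_i - \sum_j b_j$, which is zero by the case $\tau = 0$. The type is therefore $0$ if and only if $\Gamma \cap z\Lambda^\tau = 0$. With $\beta = \min_j b_j$, this is equivalent to injectivity of the map
\begin{equation}
\Gamma \cap z^\beta\Lambda \rightarrow z^\beta\Lambda/z\Lambda_b, \qquad y \mapsto P_\tau^{-1}y.
\end{equation}
This is a linear map between fixed finite-dimensional spaces, which depends continuously on $\tau$. It is injective at $\tau = 0$, and hence at some $\tau \neq 0$. Then $v = S_\tau^{-1}w$ is a generator for $\delta$, and $\Lambda(v,b) = S_\tau^{-1}\Lambda^\tau$ has type $0$.
\end{proof}

\subsection{The inductive step}
Let $\rho = (n-1,n-2,\dots,0)$. For a non-increasing vector $a \in \ZZ^n$, let $a^\flat$ denote the non-increasing rearrangement of $a - \rho$. The advantage of the nilpotent model is that we know its type exactly after a modification by $\rho$.

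\begin{nlemma}
\label{step}
If $b$ trivialises $\MM(a^\flat)$, then $b + \rho$ trivialises $\MM(a)$.
\end{nlemma}
\begin{proof}
Write $\MM(a) = (\Gamma,\Lambda,N)$. Let $\Lambda' \subset \Lambda$ be the lattice with basis $f'_i = z^{n-i}f_i$. Then $zNf'_i = f'_{i-1}$ for $i \geq 2$, and $\Gamma$ has the basis $z^{a_i-\rho_i}f'_i$. So $(\Gamma,\Lambda',zN)$ is a triple of type $a^\flat$. By Proposition \ref{degeneration}, it has a generator $v$ for which the lattice
\begin{equation}
\bigoplus_j O\,z^{b_j}(zN)^{n-j}v = \bigoplus_j O\,z^{b_j+\rho_j}N^{n-j}v
\end{equation}
has type $0$. The coefficient of $f'_n = f_n$ in $v$ is a unit, so $v$ is also a generator of $\MM(a)$.
\end{proof}

The effect of repeating this step is described by the next lemma, which is proved in Appendix \ref{sorting appendix}.

\begin{nlemma}
\label{sorting}
Let $a \in \ZZ^n$ be non-increasing and $h$-bounded.
\begin{enumerate}
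\item If $h \geq 2$, then $a^\flat$ is $(h-1)$-bounded.
\item If $h = 1$, then consecutive entries of $a^\flat$ differ by at most $1$.
\end{enumerate}
\end{nlemma}

\begin{nthm}[Theorem \ref{trivialisation in intro}]
\label{trivialisation}
Let $(\Gamma,\Lambda,\delta)$ be a triple whose type is $h$-bounded, for an integer $h \geq 1$. Then there exists a lattice $\Lambda'$, preserved by $z^{h+1}\delta$, such that $(\Gamma,\Lambda')$ has type $0$.
\end{nthm}
\begin{proof}
We show by induction on $h$ that if $a$ is $h$-bounded, then $\MM(a)$ is trivialised by some $b$ with $0 \leq b_j - b_{j+1} \leq h+1$. The result then follows from Proposition \ref{degeneration} and Lemma \ref{new level}.

Let $h=1$. By Example \ref{model}, $a^\flat$ trivialises $\MM(a^\flat)$. So $b = a^\flat + \rho$ trivialises $\MM(a)$ by Lemma \ref{step}. By Lemma \ref{sorting}(2), the consecutive differences of $b$ are $1$ or $2$.

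Let $h \geq 2$. By Lemma \ref{sorting}(1) and induction, $\MM(a^\flat)$ is trivialised by a vector $b'$ with consecutive differences in $[0,h]$. By Lemma \ref{step} we can take $b = b' + \rho$.
\end{proof}

\subsection{Concluding the proof of the upper bound}
\label{concluding}
\begin{proof}[Proof of Theorem \ref{upper bound}]
Let $V$ be the connection of a system of size $n$ and Poincar\'e rank at most $r$, with constituents of size at most $d$. Set $h = \lceil (rd+4)/n \rceil$. Let $\Gamma \subset V$ be as in Section \ref{lattices section}, and let $\Lambda$ be given by Proposition \ref{initial lattice}. Then $(\Gamma,\Lambda,z^r\theta)$ is a triple of $h$-bounded type. Theorem \ref{trivialisation} provides a lattice of level $r+h+1$ and type $0$. By Lemma \ref{type zero}, $V$ has a standard form of rank $r+h+1$.
\end{proof}

\section{Example: a self-extension of a Bessel-type connection}
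\label{example section}
Fix $r \geq 1$ and $2 \leq d \leq n/2$. Set
\begin{equation}
p = rd - 1, \qquad \sigma = \frac{p}{d} = r - \frac{1}{d}, \qquad g = n - 2d.
\end{equation}
Let $T$ be the free $\CC[x^{\pm 1}]$-module with basis $s_0,\dots,s_{d-1}$, and with $\theta s_i = s_{i+1}$ for $i < d-1$ and $\theta s_{d-1} = x^p s_0$. Let $U = T \oplus \ep T$, where $\ep^2 = 0$, with the $\CC[\ep]$-linear connection given by
\begin{align}
\theta s_i &= s_{i+1} + \ep s_i \qquad \text{for } i < d-1,\\
\theta s_{d-1} &= (x^p + \ep)s_0 + \ep s_{d-1}.
\end{align}
Both the submodule $\ep T$ and the quotient $U/\ep T$ are copies of $T$. The term $\ep s_0$ in the second equation makes the extension non-trivial at $0$, and the diagonal terms make it non-trivial at $\infty$. Finally set
\begin{equation}
M = U \oplus \CC[x^{\pm 1}]^g,
\end{equation}
with the trivial connection on the second summand, and let $\pi: M \rightarrow U/\ep T = T$ be the projection. We will bound the rank of any standard form of $V = K \otimes M$ from below. A hat denotes extension of scalars to $\hK$.

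\subsection{Lattices at zero}
\begin{nlemma}
\label{lattices at zero}
Let $L \subset \CC((x)) \otimes M$ be a $\CC[[x]]$-lattice preserved by $\theta$. Then there is an integer $c$ such that
\begin{equation}
x^c\ep s_0 \in L \qquad \text{and} \qquad \pi(L) \subset \bigoplus_i x^c\,\CC[[x]]s_i.
\end{equation}
\end{nlemma}
\begin{proof}
Let $L_0$ be the $\CC[[x]]$-span of the given basis of $M$. On the part of $L_0/xL_0$ coming from $U$, the operator $\partial = \theta - \ep$ is a single nilpotent Jordan block of size $2d$, with $\partial^d = \ep$. As $d \geq 2$, the residue $\partial + \partial^d$ is also a single nilpotent block. On the trivial summand the residue vanishes.

Since the residue is nilpotent, $L_0$ has a basis in which the matrix of $\theta$ is constant. In other words $L_0 = \CC[[x]] \otimes Z$, where $Z$ is the generalised kernel of $\theta$ in $L_0$. We have $Z = Z_U \oplus \CC^g$, where $\theta$ is a single block on $Z_U$ and zero on $\CC^g$. Let $Z' \subset Z_U$ be the unique invariant subspace of dimension $d$. The same reasoning, applied to $\ep T$, shows that $Z'$ spans the lattice $\bigoplus_i \CC[[x]]\ep s_i$. The kernel of $\pi$ on $Z$ is $Z' \oplus \CC^g$.

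For large $m$ we have $x^mL_0 \subset L \subset x^{-m}L_0$, and the generalised eigenspaces of $\theta$ on $x^{-m}L_0/x^mL_0$ are the spaces $x^kZ$. It follows that $L = \prod_k x^kZ_k$, for $\theta$-invariant subspaces $Z_k \subset Z$. Let $c$ be the least integer with $\pi(Z_c) \neq 0$. This gives the second assertion. Next take $u \in Z_c$ with $\pi(u) \neq 0$. Its component in $Z_U$ is not in $Z'$, so $\theta u \in Z_U$ generates an invariant subspace of dimension at least $d$. Hence $Z' \subset Z_c$, which gives the first assertion.
\end{proof}

\subsection{Lattices at infinity}
For $f \in \hK$, let $\deg f$ be its degree in $x$, so that $O = \{\deg \leq 0\}$. On $\widehat{T}$ define
\begin{equation}
\deg\Big(\sum_i c_is_i\Big) = \max_i\,(\deg c_i + \sigma i).
\end{equation}

\begin{nlemma}
\label{degrees}
For non-zero $w \in \widehat{T}$ we have $\deg \theta w = \deg w + \sigma$. Moreover $w,\theta w,\dots,\theta^{d-1}w$ is a basis of $\widehat{T}$, and
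\begin{equation}
\label{orthogonality}
\deg\Big(\sum_{i<d} c_i\theta^iw\Big) = \deg w + \max_i\,(\deg c_i + \sigma i).
\end{equation}
\end{nlemma}
\begin{proof}
Write $w = \sum_i y_is_i$. The sum $\sum_i y_i\theta s_i$ has degree $\deg w + \sigma$, while $\sum_i \theta(y_i)s_i$ has degree at most $\deg w$. As $\sigma > 0$, the first claim follows. Since $p$ is coprime to $d$, the numbers $\sigma i$ for $0 \leq i < d$ are distinct modulo $\ZZ$. So the non-zero terms on the left of \eqref{orthogonality} have distinct degrees, which proves the rest.
\end{proof}

The vectors $w + \ep w'$ with $\deg w, \deg w' \leq 0$, together with $O^g$, form a lattice of level $r$. So $V$ is the connection of a system of size $n$ and Poincar\'e rank at most $r$. By construction its constituents have size at most $d$.

\begin{nlemma}
\label{lattices at infinity}
Let $\Lambda \subset \widehat{V}$ be a lattice of level $R$, and set $h = R - \sigma$. Let $v \in \Lambda$ satisfy $\pi(v) \neq 0$. Then $\Lambda$ contains $\ep u$ for every $u \in \widehat{T}$ with
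\begin{equation}
\deg u \leq \deg\pi(v) - h(n-1) - \sigma.
\end{equation}
\end{nlemma}
\begin{proof}
The degree is bounded above on $\pi(\Lambda)$, and $z^R\theta$ lowers it by $h$. So $h \geq 0$, and in particular $R \geq 1$. The identity $z^{R(i+1)}\theta^{i+1} = (z^R\theta + Ri\,z^R)\,z^{Ri}\theta^i$ shows that $z^{Ri}\theta^i$ preserves $\Lambda$ for all $i \geq 0$. We proceed in three steps.

First we remove the component of $v$ in the trivial summand. If $y \neq 0$ is one of its $g$ coordinates, apply the operator $z^R(\theta - \theta(y)/y)$. As $\theta(y)/y \in O$, this operator preserves $\Lambda$ and lowers $\deg\pi(v)$ by exactly $h$. It kills that coordinate, and those of the $g$ coordinates which were zero remain so. After at most $g$ such operations we obtain $v_1 \in \Lambda \cap \widehat{U}$ such that $w = \pi(v_1)$ satisfies
\begin{equation}
\label{first step}
\deg w \geq \deg\pi(v) - hg.
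\end{equation}

Next we pass from the quotient to the submodule. By Lemma \ref{degrees}, the vectors $v_1,\theta v_1,\dots,\theta^{d-1}v_1$ form a basis of $\widehat{U}$ over $\hK[\ep]$. Write
\begin{equation}
\label{companion}
\theta^dv_1 = \sum_{i<d}(c_i + \ep e_i)\,\theta^iv_1, \qquad c_i,e_i \in \hK.
\end{equation}
Applying $\pi$ and \eqref{orthogonality} gives $\deg c_i \leq \sigma(d-i)$, so that $z^{R(d-i)}c_i \in O$. The trace of $\theta$ over $\hK[\ep]$ is $c_{d-1} + \ep e_{d-1}$ in this basis, and it is $d \cdot \ep$ in the basis $s_i$. The two differ by $\theta(\Delta)/\Delta$, where $\Delta = \Delta_0(1+\ep y)$ is the determinant of the change of basis. The coefficient of $\ep$ in this difference is $\theta(y)$, which has zero constant term. So $e_{d-1}$ has constant term $d$, and $\deg e_{d-1} \geq 0$. Now set $w_1 = z^{Rd}\sum_i e_i\theta^iw$. Multiplying \eqref{companion} by $z^{Rd}$ shows that $\ep w_1 \in \Lambda$, and \eqref{orthogonality} gives
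\begin{equation}
\label{second step}
\deg w_1 \geq \deg w + \sigma(d-1) - Rd = \deg w - hd - \sigma.
\end{equation}

Finally, $\Lambda$ contains the vectors $\ep z^{Ri}\theta^iw_1$ for $0 \leq i < d$. By \eqref{orthogonality}, their $O$-span contains $\ep u$ whenever $\deg u \leq \deg w_1 - h(d-1)$. As $g + d + (d-1) = n-1$, the result follows from \eqref{first step} and \eqref{second step}.
\end{proof}

\subsection{Concluding the proof of the lower bound}
\begin{proof}[Proof of Theorem \ref{lower bound}]
Let $v_1,\dots,v_n$ be a basis of $V$ which is a standard form of rank $R$. Let $G \in GL_n(K)$ express it in terms of the given basis of $M$. The matrix of $\theta$ is polynomial in both bases, so $G$ satisfies a linear differential equation whose only singularity in $\CC$ is a simple pole at $0$. As $G$ is single-valued near $\infty$, it extends holomorphically to $\CC^*$, and it is meromorphic at $0$. The same holds for $G^{-1}$. Hence the $v_j$ form a basis of $M$ over $\CC[x^{\pm 1}]$.

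Let $L$ be their span over $\CC[[x]]$, and $\Lambda$ their span over $O$. Then $L$ is preserved by $\theta$, the lattice $\Lambda$ has level $R$, and a non-zero element of $M$ cannot lie in both $L$ and $z\Lambda$. Let $c$ be as in Lemma \ref{lattices at zero}. As $x^c\ep s_0 \in L$, we find that
\begin{equation}
\label{not in lattice}
x^{c+1}\ep s_0 \notin \Lambda.
\end{equation}
On the other hand, the coefficient of $s_{d-1}$ in each $\pi(v_j)$ lies in $x^c\,\CC[x]$, and it is non-zero for some $j$. For this $j$ we have $\deg\pi(v_j) \geq c + \sigma(d-1)$. Applying Lemma \ref{lattices at infinity} to $v_j$, and comparing with \eqref{not in lattice}, gives
\begin{equation}
c + 1 > c + \sigma(d-2) - (R-\sigma)(n-1).
\end{equation}
Substituting $\sigma = r - 1/d$, we obtain:
\begin{equation}
R > r + \frac{r(d-2)}{n-1} - \frac{1}{d} - \frac{2d-2}{d(n-1)} > r + \frac{r(d-2)}{n-1} - \frac{2}{d}.
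\end{equation}
The last inequality holds because $n \geq 2d$.
\end{proof}

\appendix

\section{Rearranging bounded vectors}
\label{sorting appendix}
\begin{proof}[Proof of Lemma \ref{sorting}]
For (1) we allow $a$ to be real. Being $h$-bounded is a convex condition, which is invariant under permutations and under adding a constant vector. So we may assume that $\sum_i a_i = 0$, and replace $\rho$ by its translate $\overline{\rho}$ with sum zero. The first $k$ entries of $\overline{\rho}$ add up to $k(n-k)/2$, so $\overline{\rho}$ is $1$-bounded.

The vector $a$ lies in the polytope cut out of the hyperplane $\sum_i a_i = 0$ by the inequalities
\begin{equation}
a_k \geq a_{k+1}, \qquad a_1 + \dots + a_k \leq h(\overline{\rho}_1 + \dots + \overline{\rho}_k), \qquad 1 \leq k \leq n-1.
\end{equation}
By convexity, it suffices to show that $a - \overline{\rho}$ is $(h-1)$-bounded when $a$ is a vertex. If the second inequality is an equality for some $k$, then $a_k \geq h\overline{\rho}_k > h\overline{\rho}_{k+1} \geq a_{k+1}$. So for each $k$ at most one of the two is an equality. At a vertex there are at least $n-1$ equalities, hence exactly one for each $k$.

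It follows that $\{1,\dots,n\}$ splits into intervals, on each of which $a$ is constant and equal to the average of $h\overline{\rho}$. Let $\rho^\dagger$ be obtained by reversing $\overline{\rho}$ on each interval. As $\overline{\rho}$ is an arithmetic progression, we have $a = \frac{h}{2}(\overline{\rho} + \rho^\dagger)$, and so
\begin{equation}
a - \overline{\rho} = \left(\frac{h}{2} - 1\right)\overline{\rho} + \frac{h}{2}\,\rho^\dagger.
\end{equation}
Both vectors on the right are $1$-bounded. For $h \geq 2$ their coefficients are non-negative and add up to $h-1$. This proves (1).

For (2), set $c = a - \rho$. As $a$ is non-increasing, $c_{i+1} \leq c_i + 1$. The cases $k = 1$ and $k = n-1$ of Definition \ref{bounded} give $a_1 - a_n \leq n-1$, that is, $c_1 \leq c_n$. Suppose that an integer $m$ strictly between $\min_i c_i$ and $\max_i c_i$ is not an entry of $c$. The sequence cannot pass from below $m$ to above $m$, so all entries greater than $m$ precede all entries less than $m$. Then $c_1 > m > c_n$, a contradiction. The entries of $c$ therefore fill an interval of integers, which proves (2).
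\end{proof}

\end{document}
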